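\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\pt}{\partial}

\begin{document}
\title{\bf Metrics of positive Ricci curvature\\ on bundles of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a vector bundle of large rank over a closed manifold $B$
admits a complete metric of positive Ricci curvature if and only if
$\pi_1(B)$ is virtually nilpotent. The rank needed depends only on
$\dim B$ and $\pi_1(B)$. If $B$ is simply-connected of dimension
$n\ge 3$, then $B\times\R^p$ and $B\times S^{p-1}$ admit such metrics
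for all $p\ge 2n$.
\end{abstract}

\section{Introduction}

A complete open manifold of nonnegative sectional curvature is a vector
bundle over a closed nonnegatively curved manifold~\cite{CG}, and the Betti
numbers of the base are bounded in terms of its dimension~\cite{Gr1}.
For Ricci curvature no such bound holds~\cite{SY}, and the classical
restriction concerns the fundamental group. By work of J.~Milnor and
M.~Gromov~\cite{Mil,Gr2}, a finitely generated fundamental group of a complete
manifold with $\Ric\ge 0$ is virtually nilpotent. G.~Wei and
B.~Wilking~\cite{Wei,Wil} showed that all such groups occur, even with $\Ric>0$.

In~\cite{BW} I.~Belegradek and G.~Wei considered the total space $E(\xi)$ of a
vector bundle $\xi$ over a closed manifold $B$. They constructed complete metrics
with $\Ric>0$ on $E(\xi)\times\R^p$, for $p$ large depending on $\xi$, when $B$
is an iterated fiber bundle built from closed manifolds with $\Ric\ge 0$ using
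isometric structure groups, and for certain other bases of almost nonnegative
Ricci curvature. Following~\cite{W2}, they suggested that almost nonnegative
Ricci curvature alone should suffice.

We show that no curvature assumption on $B$ is needed, and that $p$ can be chosen
independently of $\xi$.

\begin{thm}\label{thm: main}
Let $B$ be a connected $n$-manifold which is closed or, more generally, is the
interior of a compact manifold. Suppose that $\Gamma=\pi_1(B)$ is virtually
nilpotent. Then there is a number $m$, depending only on $n$ and $\Gamma$, such that
the total space of every vector bundle of rank $\ge m$ over $B$ admits a complete
metric of positive Ricci curvature.
\end{thm}

\begin{cor}\label{cor: iff}
(1) Let $\xi$ be a vector bundle over the interior $B$ of a compact connected
manifold. Then $E(\xi)\times\R^p$ admits a complete metric with $\Ric>0$ for all
large $p$ if and only if $\pi_1(B)$ is virtually nilpotent.\\
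(2) In particular, such metrics exist whenever $B$ is a closed manifold of almost
nonnegative Ricci curvature.\\
(3) A finite connected complex is homotopy equivalent to a complete manifold with
$\Ric>0$ if and only if its fundamental group is virtually nilpotent.
\end{cor}

Part (2) confirms the suggestion of~\cite{W2,BW} for closed manifolds, and it
contains the main theorem of~\cite{BW}. When $\Gamma$ is finite we also obtain closed
examples, and when $\Gamma$ is trivial the bound is explicit.

\begin{thm}\label{thm: finite}
Let $B$ be a closed connected manifold of dimension $n\ge 3$ with finite fundamental
group $\Gamma$. There is a number $d=d(n,\Gamma)$, equal to $2n$ if $\Gamma$ is
trivial, such that for every vector bundle $\xi$ of rank $\ge d$ over $B$, both $E(\xi)$
and the sphere bundle $S(\xi)$ admit complete metrics with $\Ric>0$.
\end{thm}

Thus a closed connected manifold $B$ has finite fundamental group if and only if
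$B\times S^p$ admits $\Ric>0$ for all large $p$.

J.~Nash and L.~B\'erard-Bergery~\cite{Nash,BB} obtained the conclusions of
Theorem~\ref{thm: finite} in every rank $\ge 3$, assuming that $B$ itself has $\Ric>0$.
By a theorem of J.~Lott~\cite{Lot}, $B\times S^p$ has $\Ric>0$ for large $p$ as soon as
the closed manifold $B$ has a weighted metric of positive Bakry--\'Emery Ricci
curvature. P.~Reiser and F.~Tripaldi~\cite{RT} found such weighted metrics on all closed
simply-connected spin $5$-manifolds, among other examples, and W.-Q.~Li~\cite{Li} found
them on all homotopy spheres of dimension $\ge 7$. Our weighted metrics live on
a disk bundle over $B$ rather than on $B$, and this is why they exist for every $B$.

To prove Theorem~\ref{thm: main} we embed $B$ in a closed manifold $Z$, built from a
nilmanifold and a Stiefel manifold, so that $Z$ arises from a tubular neighborhood $W$
of $B$ by attaching handles of index $\ge 3$. The product $Z\times\R^p$ has positive
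Bakry--\'Emery Ricci curvature by the method of~\cite{Wei}. The main step,
Lemma~\ref{lem: remove}, shows that one can remove a submanifold of codimension $\ge 3$,
keeping the curvature positive and creating a strictly convex boundary. After removing the
cocores of the handles we are left with $W\times\R^p$. Finally, we turn the weight into
the radius of a small sphere, which collapses along the boundary.

The neck used in the main step is a modification of the one of J.-P.~Sha and
D.~Yang~\cite{SY}. Related weighted constructions appear in~\cite{HNW,RT}, at points,
and in~\cite{RT}, along round totally geodesic spheres. The new feature here is that
nothing is assumed about the geometry of the submanifold. The use of handles is modelled
on the work of Gromov and Lawson on scalar curvature~\cite{GL}.

The number $m$ has to depend on $\Gamma$. We do not know whether it has to depend
on $n$, and we do not claim that our bounds are optimal. In particular, we do not answer
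the question in~\cite{BW} about products of simply-connected Ricci-flat manifolds with $\R^2$.

Section~\ref{sec: tame} sets up notation, and Section~\ref{sec: ambient} describes $Z$.
The neck is constructed in Section~\ref{sec: neck}, and the handles are removed in
Sections~\ref{sec: bend}--\ref{sec: corners}. In Section~\ref{sec: cap} we get rid of the
weight. The two theorems are proved in Section~\ref{sec: bundles}, and
Section~\ref{sec: no} deals with the converse.

\section{Weighted metrics of polynomial growth}\label{sec: tame}

For a metric $g$ and a function $f$ we write
\[\Ric_f(g)=\Ric(g)+\Hess f-\tfrac12\,df^2 .\]
If $N\ge 2$ and $w$ is a positive multiple of $e^{-f/N}$, then
\begin{equation}\label{eq: w}
\Ric(g)-N\frac{\Hess w}{w}=\Ric(g)+\Hess f-\frac{df^2}{N}\ \ge\ \Ric_f(g).
\end{equation}
The second fundamental form $\II$ of a boundary is signed so that it is positive for a
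Euclidean ball.

The tubes that we remove become thinner at infinity, and we need to know that this happens
at a polynomial rate. For Theorem~\ref{thm: finite} one can take $p=0$ in what follows.
Then all smooth objects are tame, and $K$ and $\tau$ are constants.

Let $Z$ be a compact manifold, possibly with corners. On $Z\times\R^p$ put
$r=(1+|y|^2)^{1/2}$, where $y\in\R^p$. Fix the product of a metric on $Z$ with the Euclidean
metric, and let $\bar\nabla$ be its connection. A tensor $T$, defined on a part of
$Z\times\R^p$, is {\it tame with exponent} $a$ if
\[|\bar\nabla^jT|\le C_j\,r^{a(j+1)}\quad\text{for all } j\ge 0.\]
A map between such spaces is tame if it changes $y$ by a bounded amount and its derivatives,
in fixed charts, satisfy such bounds. For metrics and diffeomorphisms we also require the
inverse to be tame. The letter $K$ denotes a function of the form $Cr^a$, which may change
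from line to line.

A {\it tame domain} is a closed subset $\Omega$ which, in the ball of radius $K^{-1}$ about each
of its boundary points, has the form $\{v\ge 0\}$ with $v$ tame and $|dv|\ge K^{-1}$, all bounds
being uniform. An example is $W\times\R^p$, where $W$ is a compact manifold with boundary.

Tameness is preserved by sums, products, derivatives and compositions, and by inverting a matrix
whose inverse has norm $\le K$. For tame data, the geodesic equation and the inverse function
theorem have tame solutions on balls of radius $K^{-1}$. Indeed, after magnifying the coordinates
by a suitable power of $r$, the derivatives of the data become bounded, and the usual statements apply.
In particular, for a tame metric the normal exponential map of $S\times\R^p$, where $S$ is a closed
submanifold of $Z$, is a tame diffeomorphism on a tube of radius $K^{-1}$. The same holds for the boundary
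of a tame domain.

We call a pair $(g,f)$ {\it admissible} if $g$ is complete, $g$ and $f$ are tame, and
$\Ric_f(g)\ge K^{-1}g$. A boundary face is {\it strictly convex} if $\II\ge K^{-1}g$.
Three conventions are in force throughout.

\medskip\noindent
(C1) A {\it small function} is $\tau=\varepsilon r^{-b}$, where first $b$ is taken large and then
$\varepsilon$ is taken small. Note that $|\bar\nabla^j\tau|\le C_{j,b}\,\tau$. While $\tau$ is being chosen,
the exponent in $K$ depends on neither $b$ nor $\varepsilon$, and the constant in $K$ does not depend on
$\varepsilon$. So we may assume $K\tau\le K^{-1}$ for any finitely many given $K$'s. Once chosen, $\tau$ becomes
part of the tame data.

\medskip\noindent
(C2) In each construction, the new exponents, including $b$, depend only on the given exponents and on $\dim Z$.
The given constants, the number $p$, and any fixed data on compact manifolds affect only the new constants.
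This is so because we use only the operations listed above, a number of times bounded in terms of $\dim Z$,
and we bound inverse matrices directly, never by determinants.

\medskip\noindent
(C3) The constructions in Sections~\ref{sec: bend}--\ref{sec: corners} use only the given data, the function $r$,
and fixed data on compact manifolds. Hence they preserve invariance under $O(p)$, provided the domain is
invariant. They change $f$ only by adding bounded functions and composing with tame diffeomorphisms. Hence if
$f-A\log r$ is bounded, for some constant $A$, then it remains so.

\medskip
We fix a cutoff function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.
We also fix a smooth even function $\sigma$ such that $\sigma(s)=|s|$ for $|s|\ge 1$, and $\sigma''$ is positive
and nonincreasing on $[0,1)$. Since $1-\sigma'(s)=\int_s^1\sigma''$, we have
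\begin{equation}\label{eq: sigma}
0\le 1-\sigma'\le\sigma''\quad\text{on }[0,\infty).
\end{equation}

\section{Choosing the ambient manifold}\label{sec: ambient}

The first lemma is a variation on the constructions in~\cite{Wei,Wil,BW}.

\begin{lem}\label{lem: Z}
Given $n$ and a finitely generated virtually nilpotent group $\Gamma$, there is a closed manifold $Z$ of
dimension $\ge 2n+6$, with $\pi_1(Z)=\Gamma$ and $\pi_i(Z)=0$ for $2\le i\le n+2$, with the following property.
For every $A>0$ and all $p\ge p_0(Z,A)$, the product $Z\times\R^p$ has an $O(p)$-invariant admissible pair $(g,f)$
with $f=A\log r$, whose exponents do not depend on $A$ or $p$. If $\Gamma$ is finite, then $Z$ has a metric with $\Ric>0$.
\end{lem}

\begin{proof}
Let $\Gamma_0$ be a torsion-free nilpotent normal subgroup of finite index in $\Gamma$, let $Q=\Gamma/\Gamma_0$, and let
$G$ be the Malcev completion of $\Gamma_0$. Automorphisms of $\Gamma_0$ extend uniquely to $G$, so $\Gamma$ is a
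cocompact lattice in an extension of $G$ by $Q$. This extension splits, by induction on a central series, because
$H^2(Q,\cdot)$ vanishes on real vector spaces. Thus $\Gamma\subset G\rtimes Q$ acts on $G$.

Embed $Q$ in $O(|Q|)$, and put $j=2n+6$. The Stiefel manifold $M=O(|Q|+j)/O(j)$ is $(j-1)$-connected. Its normal
homogeneous metric $g_M$ has $\Ric>0$~\cite{Nash}, and $Q$ acts on it freely by isometries. Set $Z=(G\times M)/\Gamma$.
The action is free, and $Z$ has the required homotopy groups. If $\Gamma$ is finite, then $G$ is a point.

Choose a $Q$-invariant inner product on the Lie algebra of $G$, and split the lower central series orthogonally as
$V_1\oplus V_2\oplus\cdots$. Multiply lengths in $V_i$ by $r^{1-2i}$, and lengths in $M$ by $r^{-1}$. This defines metrics
$g_r$ on $Z$ for $r\ge 1$. Since $[V_i,V_j]\subset\bigoplus_{l\ge i+j}V_l$, the structure constants of $G$ in a
$g_r$-orthonormal basis are $O(r^{-1})$. Hence $\Ric(g_r)\ge -Cr^{-2}g_r$.

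With $s=|y|$ and $F=s\,r^{-1/2}$ define
\[g=g_r+ds^2+F^2g_{S^{p-1}}=g_r+\frac{|dy|^2}{r}+\frac{\langle y,dy\rangle^2}{r(r+1)} .\]
This metric is smooth, complete and tame, with exponents independent of $p$.

Consider the base metric $\check g=g_r+ds^2$. The shape operator of its slices is left-invariant on $G$ and scalar on $M$.
Its eigenvalues are $-(2i-1)s/r^2$, and its covariant derivatives along and across the slices are $O(r^{-2})$.
The Gauss, Codazzi and Riccati equations give $\Ric(\check g)\ge -Cr^{-2}\check g$, with $C$ depending only on $Z$.
Next,
\[\frac1{2s}\le\frac{F'}F\le\frac1s,\qquad -\frac{F''}F=\frac{6+s^2}{4r^4},\qquad
\frac{1-F'^2}{F^2}\ge\frac1{r+1}.\]
So $-\Hess F/F\ge\check g/(4r^2)$. The tensor $\Ric(g)$ equals $\Ric(\check g)-(p-1)\Hess F/F$ on the base, it equals
$(p-2)(1-F'^2)/F^2-\Delta F/F$ on unit vectors tangent to the sphere, and it has no mixed terms. Finally, the eigenvalues
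of $\Hess f$ and $df^2$ are $O(r^{-2})$, uniformly in $p$. Therefore
$\Ric_f(g)\ge\big(\frac{p-2}4-C(Z,A)\big)r^{-2}g$.
\end{proof}

\begin{lem}\label{lem: handles}
Let $Z$ be a closed connected manifold of dimension $d\ge 6$ with $\pi_2(Z)=0$. Let $V\subset Z$ be a compact connected
submanifold of codimension $\ge 3$ such that $\pi_1(V)\to\pi_1(Z)$ is an isomorphism, and let $W$ be a closed tubular
neighborhood of $V$, with corners rounded. Then $Z$ is obtained from $W$ by attaching handles of index $\ge 3$.
\end{lem}

\begin{proof}
Let $Y=Z\setminus\operatorname{int}W$. By general position, $\pt W$ and $Y$ are connected, and their fundamental groups map
isomorphically to $\pi_1(Z)$. The Hurewicz theorem and excision, applied in the universal covers, give
$\pi_2(Y,\pt W)=\pi_2(Z,W)=0$. By~\cite[Theorem 3]{Wal}, a compact $d$-dimensional cobordism which is $j$-connected relative to
its incoming boundary, with $j\le d-4$, has a handle decomposition on that boundary without handles of index $\le j$.
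Take $j=2$.
\end{proof}

\section{Computing the Ricci curvature of a neck}\label{sec: neck}

Let $k\ge 3$ and $\alpha=(k-2)/2$. Let $L=[0,\infty)\times S^{k-1}$, with coordinates $(\rho,\theta)$. We identify the
interior of $L$ with $\R^k\setminus 0$ by $u=\rho\theta$, so that $|du|^2=d\rho^2+\rho^2g_{S^{k-1}}$ is a smooth tensor on $L$.

\begin{lem}\label{lem: neck}
For every $l\ge 0$ there are smooth functions $\varphi,\psi$ and a smooth symmetric tensor $P$ on $L$ such that
$\gamma=e^{2\psi}|dx|^2+|du|^2+P$ is a metric on $\R^l\times L$, and\\
(1) $\Ric_\varphi(\gamma)\ge c\,(1+\rho)^{-\alpha-2}\gamma$ for some $c>0$;\\
(2) the boundary $\rho=0$ has $\II>0$;\\
(3) for $\rho\ge 1$, the $j$-th derivatives of $\varphi,\psi,P$ in the coordinates $u$ are $O(\rho^{-\alpha-j})$, for all $j\ge 0$.
\end{lem}

\begin{proof}
As in~\cite{SY}, let $h(t)$ solve
\[h''=\tfrac\alpha2\,h^{-\alpha-1},\qquad h(0)=1,\qquad h'(0)=0 .\]
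Then $h$ is even and convex, and $h'^2=1-h^{-\alpha}$. For small $\kappa>0$ put $H(t)=h(t+2\kappa)$. On $t\ge-\kappa$ we have
$H'>0$ and $H'\ge h'$. Since $h'$ and $h''$ are bounded, $H/h\to 1$ and $H'-h'\to 0$ uniformly as $\kappa\to 0$.
On $[-\kappa,\infty)\times S^{k-1}$ set
\[\gamma_L=dt^2+h^2g_{S^{k-1}},\qquad \varphi=-2\log H',\qquad \psi_0=H^{-\alpha}.\]

Here $\Ric_\varphi(\gamma_L)=\Ric(\gamma_L)-2\Hess(H')/H'$. As $k-1=2\alpha+1$, its radial eigenvalue is
\[-(k-1)\frac{h''}h-2\frac{H'''}{H'}=-\frac{\alpha(2\alpha+1)}2\,h^{-\alpha-2}+\alpha(\alpha+1)H^{-\alpha-2},\]
and its spherical eigenvalue is
\[-\frac{h''}h+(k-2)\frac{1-h'^2}{h^2}-2\frac{h'H''}{hH'}\ \ge\ \frac{3\alpha}2\,h^{-\alpha-2}-\alpha\,\frac{H^{-\alpha-1}}h .\]
For $H=h$ both right-hand sides equal $\frac\alpha2h^{-\alpha-2}$. So for small $\kappa$ they are at least
$\frac\alpha4h^{-\alpha-2}$.

With $\Delta_\varphi=\Delta-\langle\nabla\varphi,\nabla\cdot\rangle$ we compute
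\[-\Delta_\varphi\psi_0=\alpha H^{-\alpha-2}\Big((2\alpha+1)\frac Hh\,h'H'-(\alpha+1)H'^2+\frac{3\alpha}2H^{-\alpha}\Big).\]
For $H=h$ the bracket is $\alpha h'^2+\frac{3\alpha}2h^{-\alpha}\ge\alpha$. So for small $\kappa$ it is at least $\alpha/2$.
Fix such a $\kappa$.

Now let $\psi=\varepsilon\psi_0$ and $\gamma=e^{2\psi}|dx|^2+\gamma_L$. The tensor $\Ric_\varphi(\gamma)$ has no mixed terms. It equals
\[-\Delta_\varphi\psi-l\,|\nabla\psi|^2\]
on unit vectors tangent to $\R^l$, and it equals
\[\Ric_\varphi(\gamma_L)-l\,(\Hess\psi+d\psi^2)\]
on the other factor. Both $|\Hess\psi_0|$ and $|\nabla\psi_0|^2$ are $O(h^{-\alpha-2})$. Hence
$\Ric_\varphi(\gamma)\ge c\,h^{-\alpha-2}\gamma$ for small $\varepsilon>0$. At $t=-\kappa$ the principal curvatures are $-h'/h$ and
$-\psi'$, and both are positive.

Finally, choose a diffeomorphism $t\mapsto\rho$ from $[-\kappa,\infty)$ to $[0,\infty)$ with $\rho=h(t)$ for large $t$, and put
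$P=\gamma_L-|du|^2$. This gives (1) and (2). For large $\rho$ we have $P=(\rho^\alpha-1)^{-1}d\rho^2$ and
$\varphi=-\log(1-H^{-\alpha})$. Moreover $H=\rho+O(1)$, and the equation for $h$ gives $d^jH/d\rho^j=O(\rho^{1-j})$. This proves (3).
\end{proof}

\section{Bending the boundary}\label{sec: bend}

We now make a strictly convex boundary totally geodesic. Deformations of this kind are familiar from~\cite{Per,BH}.
Note that the weight is left unchanged, and that it need not extend smoothly to the double.

Let $(g,f)$ be admissible on a tame domain $\Omega$ with strictly convex boundary. In the normal collar write
$g=dt^2+g_t$, where $t$ is the distance to $\pt\Omega$. Let $\tau$ be a small function, restricted to $\pt\Omega$. At a point
$(x,t)$ of the collar put
\begin{equation}\label{eq: bend}
\hat g=dt^2+g_T,\qquad T=\tau(x)\,\sigma\big(t/\tau(x)\big).
\end{equation}
This formula is smooth and even in $t$, and $\hat g=g$ for $t\ge\tau$.

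\begin{lem}\label{lem: bend}
The pair $(\hat g,f)$ is admissible. For $t\le\tau/2$ the metric $\hat g$ satisfies
\[\Ric(\hat g)\ge\hat g,\qquad \Hess t\le 0,\qquad \Delta t\le -t .\]
\end{lem}

\begin{proof}
Let $t\le\tau$ and $\mu=\sigma''(t/\tau)$. The quantities $T-t$, $\pt_xT$ and $\pt_x^2T$ are $O(K\tau)$. By~\eqref{eq: sigma},
$\pt_tT=1+O(\mu)$. Also $\pt_x\pt_tT=O(K\mu)$ and $\pt_t^2T=\mu/\tau$.

It follows that $\hat g-g=O(K\tau)$, and that the $2$-jets of $\hat g$ and $g$ differ by $O(K(\tau+\mu))$, except for one term.
The exception is the term $-2(\mu/\tau)\II_T$ in $\pt_t^2\hat g$, where $\II_t=-\frac12\pt_tg_t\ge K^{-1}g_t$. It adds
\[\frac\mu\tau\big(\II_T+(\tr\II_T)\,dt^2\big)\ \ge\ K^{-1}\frac\mu\tau\,g\]
to the Ricci tensor. Hence
\[\Ric_f(\hat g)\ge\Ric_f(g)+\big(K^{-1}\mu/\tau-K\mu-K\tau\big)g\ge K^{-1}g\]
for small $\tau$. Clearly $\hat g$ is tame and complete.

For $t\le\tau/2$ we have $\mu\ge\sigma''(\frac12)>0$, so the term $K^{-1}\mu/\tau$ dominates and $\Ric(\hat g)\ge\hat g$.
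Finally, $\Hess t=-\sigma'(t/\tau)\II_T$, and $\sigma'(t/\tau)\ge\sigma''(\frac12)\,t/\tau$. This gives the other two inequalities.
\end{proof}

Let $W$ be a compact manifold with a fixed collar $\pt W\times[0,1)$, and let $DW$ be the double of $W$ formed with this collar.
We call a pair on $W\times\R^p$ {\it doubling} if its metric extends to a reflection-invariant tame metric on $DW\times\R^p$.
If $\pt W$ is empty, then every admissible pair is doubling.

\begin{lem}\label{lem: double}
If $W\times\R^p$ has an admissible pair with strictly convex boundary, then it has a doubling admissible pair.
\end{lem}

\begin{proof}
Use the coordinates $(x,s)$ of the fixed collar, with $x\in\pt W\times\R^p$. Let $\mathbf n$ be the inward unit normal and
$\lambda(x)=1/ds(\mathbf n)$. Write $\exp_x(s\lambda\mathbf n)=(X(x,s),S(x,s))$. Then $X(x,0)=x$ and $S=s+O(Ks^2)$.
For a small function $\tau$ define
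\[\Psi(x,s)=\big(X(x,\bar s),\ s+S(x,\bar s)-\bar s\big),\qquad \bar s=\chi(s/\tau(x))\,s .\]
This map is the identity for $s=0$ and for $s\ge\tau$, and it sends the interior to the interior. Up to an error $O(K\tau)$, its
differential is block triangular, with identity blocks on the diagonal and with norm $\le K$. So $|(d\Psi)^{-1}|\le K$.
Being a proper local diffeomorphism that is one-to-one over the boundary, $\Psi$ is a tame diffeomorphism.

After pulling back the pair by $\Psi$, the normal collar coordinates near the boundary are $(x,t)$ with $t=\lambda(x)s$.
Apply Lemma~\ref{lem: bend} with a new small function. The metric~\eqref{eq: bend} is even in $t$, and hence in $s$.
\end{proof}

\section{Removing a submanifold}\label{sec: remove}

Let $S\subset W$ be a compact submanifold with $\pt S=S\cap\pt W$, which is a product in the collar. Assume that $S$ has
codimension $k\ge 3$ and trivial normal bundle. Let $W'$ be the result of replacing $S$ by its normal sphere bundle, that is,
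of introducing polar coordinates along $S$. Then $W'$ is diffeomorphic to the complement of an open tubular neighborhood of $S$.
Its boundary consists of an {\it old face}, coming from $\pt W$, and a {\it new face} $S\times S^{k-1}$.

\begin{lem}\label{lem: remove}
If $W\times\R^p$ has a doubling admissible pair $(g,f)$, then $W'\times\R^p$ has an admissible pair $(g',f')$ for which the old
face is totally geodesic and the new face is strictly convex.
\end{lem}

\begin{proof}
Let $\Sigma=DS\times\R^p\subset DW\times\R^p$. Take a reflection-invariant frame of the normal bundle of $DS$. Project it to the
$g$-normal bundle of $\Sigma$, and orthonormalize it. The normal exponential map now gives tame coordinates
$(x,z)\in\Sigma\times\R^k$, $|z|\le K^{-1}$, in which the reflection acts on $x$ only, and
\[g=g_\Sigma+|dz|^2+E,\qquad E\text{ tame},\qquad E|_{z=0}=0 .\]
Let $\tau$ be a small function, restricted to $\Sigma$. Put $\delta=\tau^7$ and $u=z/\delta(x)$. In polar coordinates, $u$ is a smooth
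map to $L$. With the data of Lemma~\ref{lem: neck} for $l=\dim\Sigma$, define
\begin{align*}
g'&=g+\chi(|z|/\tau)\,\Big(\big(e^{2\psi(u)}-1\big)g_\Sigma+\delta^2\,u^*P\Big),\\
f'&=f+\chi(|z|/\tau)\,\varphi(u).
\end{align*}
The tensor $g'$ is defined on the double and is invariant under the reflection, so the old face is totally geodesic.
The function $f'$ is defined on the half where $f$ is, and all estimates below are made there.

Fix $x_0\in\Sigma$ and put $\delta_0=\delta(x_0)$. Take tame coordinates $x$ on $\Sigma$ in which $g_\Sigma$ is Euclidean at $x_0$.
Replace $z$ by $\delta_0z/\delta(x)$, so that now $u=z/\delta_0$. Since the derivatives of $\log\delta$ are bounded by $K$, the
metric $g$ is still Euclidean at $(x_0,0)$, and its first two derivatives are still bounded by $K$. We estimate the curvature
at a point $(x_0,z)$, distinguishing three cases. The constants $c,C>0$ below depend only on the neck and on $\chi$.

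\medskip\noindent
{\it Case 1: $|z|\le\delta_0$.}
Use the coordinates $((x-x_0)/\delta_0,\rho,\theta)$. Up to a constant added to $f'$, the pair $(\delta_0^{-2}g',f')$ differs from
$(\gamma,\varphi)$ by $O(K\delta_0)$ in $C^2$. By Lemma~\ref{lem: neck}, $g'$ is a metric, $\Ric_{f'}(g')\ge c\,\delta_0^{-2}g'$, and the
new face has $\II\ge c\,\delta_0^{-1}g'$.

\medskip\noindent
{\it Case 2: $\delta_0\le|z|\le\tau/2$.}
Put $\ell=|z|$ and $\eta=(\delta_0/\ell)^\alpha$. Divide the coordinates $(x,z)$ by $\ell$, and divide all metrics by $\ell^2$.
The tensor $\Ric_f$ is a smooth function $\mathcal R$ of the $2$-jet of a pair. It does not involve the value of $f$, which we omit
from the jet. Let $J$ be the jet of the Euclidean metric with constant weight, so that $\mathcal R(J)=0$. At our point, the jets of
$(g,f)$, of the rescaled neck, and of $(g',f')$ are, respectively,
\[J+e,\qquad J+M,\qquad J+e+M+e',\]
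where
\[|e|\le K\ell,\qquad |M|\le C\eta,\qquad |e'|\le K\ell\eta .\]
The bound on $M$ is Lemma~\ref{lem: neck}(3). The term $e'$ comes from the variation of $g_\Sigma$ and of $\delta(x)/\delta_0$,
multiplied by the coefficients of $M$.

The segment from $J$ to $J+M$ stays in a fixed compact set of jets of metrics. So the second derivatives of $\mathcal R$ are bounded
near it, and
\[\big|\mathcal R(J+e+M+e')-\mathcal R(J+e)-\mathcal R(J+M)\big|\le C\big(|e|\,|M|+|e'|\big)\le K\ell\eta .\]
By Lemma~\ref{lem: neck}(1), $\mathcal R(J+M)\ge c\eta$. Scaling back, and using $K\ell\le K\tau<c$, we get
\[\Ric_{f'}(g')\ge\Ric_f(g)+(c-K\ell)\,\eta\,\ell^{-2}g\ge\Ric_f(g).\]
In this region $g'$ and $g$ are uniformly equivalent.

\medskip\noindent
{\it Case 3: $\tau/2\le|z|\le\tau$.}
In the same rescaled coordinates, the jets of $(g',f')$ and $(g,f)$ differ by $O(\eta)$. Here $\eta\le C\tau^{6\alpha}\le C\tau^3$,
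because $\alpha\ge\frac12$. So $\Ric_{f'}(g')\ge\Ric_f(g)-C\tau g\ge K^{-1}g$.

\medskip
The three cases also show that $g'\ge cg$, so $g'$ is complete. Now fix $\tau$. The pair $(g',f')$ is tame in the polar coordinates
$(x,|z|,z/|z|)$, and it remains to compare these with the polar coordinates of a fixed tubular neighborhood of $DS$.
Each of the two transition maps has the form $(x,z)\mapsto(X(x,z),U(x,z)z)$, where $X$ and the matrices $U$, $U^{-1}$ are tame.
In polar coordinates it becomes
\[(x,\rho,\theta)\mapsto\big(X,\ \rho\,|U\theta|,\ U\theta/|U\theta|\big),\]
which is smooth and tame up to $\rho=0$.
\end{proof}

\section{Rounding corners}\label{sec: corners}

Let $\Omega_0$ be either $W'\times\R^p$, where $W'$ is a compact manifold with corners and with two boundary faces, or
$W\times\{y_p\ge 0\}$, where $W$ is a compact manifold with boundary. Faces may be disconnected. Let $u_1,u_2\ge 0$ be defining
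functions of the two faces, each of which is either a fixed function on the compact factor or the coordinate $y_p$.

\begin{lem}\label{lem: corner}
Let $(g,f)$ be admissible on $\Omega_0$. Suppose that the first face is totally geodesic and the second is strictly convex.
Then, after a $C^2$-small conformal change of $g$, one can round the corner so as to get a tame domain $\Omega\subset\Omega_0$ with
strictly convex boundary, on which $(g,f)$ is admissible. If $\Omega_0=W'\times\R^p$, then $\Omega$ is tamely diffeomorphic to
$W''\times\R^p$, where $W''$ is $W'$ with its corner rounded.
\end{lem}

\begin{proof}
Multiply $g$ by $e^{-2\tau u_1}$, with $\tau$ small. The pair stays admissible, and the second face stays strictly convex.
The principal curvatures of the first face become $\tau|du_1|$. Fix this metric, for which both faces are strictly convex.

On the $i$-th face, the restriction of $\Hess u_i$ to the face is $-|du_i|\,\II$. So for a suitably large $\Lambda=Cr^a$ the function
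$v_i=u_i-\Lambda u_i^2$ satisfies $\Hess v_i\le-K^{-1}g$ at the points of that face, and therefore on $\{u_i\le K^{-1}\}$.
With a new small function $\tau$, consider on $\{u_1,u_2\le K^{-1}\}$ the function
\[v=v_1+v_2-\tau\,\sigma\Big(\frac{v_1-v_2}\tau\Big).\]
It equals $2\min(v_1,v_2)$ where $|v_1-v_2|\ge\tau$, and it is negative only where $v_1,v_2\le\tau$. Let $\Omega$ be $\Omega_0$ with
the set $\{v<0\}$ removed. The function $(s,\tau)\mapsto\tau\sigma(s/\tau)$ is convex and has bounded gradient. Hence
\[\Hess v\le(1-\sigma')\Hess v_1+(1+\sigma')\Hess v_2+K\tau g\le-K^{-1}g .\]
Choose a fixed vector field $X$ with $du_i(X)=1$ near the $i$-th face, for $i=1,2$. On the rounded part of $\pt\Omega$ we have
$dv(X)=2+O(K\tau)\ge 1$. So $\Omega$ is a tame domain with strictly convex boundary, and $X$ is transverse to $\pt\Omega$.

If $\Omega_0=W'\times\R^p$, take $X$ tangent to $W'$, and take $\pt W''$ transverse to $X$ and close to $\pt W'$. In the collar of
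$\pt W''\times\R^p$ given by the flow of $X$, the hypersurface $\pt\Omega$ is the graph of a tame function with small values.
Sliding along the flow lines gives the required diffeomorphism.
\end{proof}

\begin{prop}\label{prop: W}
Suppose that a closed manifold $Z$ is obtained from a compact manifold $W$ by attaching handles of index $\ge 3$. If $Z\times\R^p$ has an
admissible pair, then $W\times\R^p$ has an admissible pair with strictly convex boundary.
\end{prop}

\begin{proof}
Let $d=\dim Z$. Order the handles by index, so that $Z=W_d\supset\dots\supset W_2=W$, where $W_k$ is $W_{k-1}$ with $k$-handles attached.
The cocores of the $k$-handles form a submanifold $S\subset W_k$ of codimension $k\ge 3$ with trivial normal bundle. Removing a tubular
neighborhood of $S$ and rounding the corner gives $W_{k-1}$. So Lemmas~\ref{lem: double}, \ref{lem: remove} and~\ref{lem: corner}
lead from $W_k$ to $W_{k-1}$. There are at most $d-2$ steps, so (C2) is respected.
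\end{proof}

\section{Turning the weight into a sphere}\label{sec: cap}

The next lemma is a version of the warped product construction of~\cite{Lot} that allows a boundary and a twisted fiber.

\begin{lem}\label{lem: cap}
Let $(g,f)$ be admissible on a tame domain $\Omega\subset W\times\R^p$ with strictly convex boundary, where $W$ is compact. Let $\zeta$ be
a Euclidean vector bundle of rank $N+1\ge 3$ over $W$. If $p>0$, assume that $f-A\log r$ is bounded, where $A/N$ exceeds a certain number
that depends only on $\dim W$ and on the exponents of $\Omega$ and $(g,f)$. Then the boundary $X$ of the disk bundle of $\zeta$ over $\Omega$,
with corners rounded, has a complete metric with $\Ric>0$.
\end{lem}

\begin{proof}
The manifold $X$ is the sphere bundle of $\zeta$ over $\Omega$, with each fiber over $\pt\Omega$ collapsed to a point. Replace $g$ by the
metric $\hat g$ of Lemma~\ref{lem: bend}, and fix the function $\tau$ used there.

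Take a metric connection on $\zeta$ over $W$, and lift it to $\Omega$. Pull it back by the tame self-map of $\Omega$ which is given in the
collar by $(x,t)\mapsto(x,(1-\chi(t/\tau))t)$ and is the identity elsewhere. This map is homotopic to the identity, so the bundle is unchanged.
For $t\le\tau/2$ the new connection $D$ is pulled back from $\pt\Omega$. Its curvature $\mathcal F$ is tame, and $\mathcal F(\pt_t,\cdot)=0$ for
$t\le\tau/2$.

Let $w=\varepsilon e^{-f/N}$. Then $|\nabla w|+|\Hess w|\le Kw$ and $w\le C\varepsilon r^{-A/N}$. By the assumption on $A$, we can use $w$ as a
small function in the sense of (C1). In particular, we may assume that $|\nabla w|\le\frac14$, and that $2w<\tau/2$ in the collar.

Fix a smooth concave function $\omega$ with $\omega(s)=s$ for $s\le\frac12$ and $\omega(s)=1$ for $s\ge 2$. Put $R=w\,\omega(t/w)$ in the collar,
and $R=w$ elsewhere. On the sphere bundle, with fiber coordinate $\theta$, consider
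\[g_X=g+R^2|D\theta|^2 .\]
Near $\pt\Omega$ we have $R=t$. In terms of $v=t\theta$ the metric there is $g_T+|Dv|^2$, and $T$ is a smooth function of $x$ and $|v|^2$.
So $g_X$ is a smooth metric on $X$. It is complete, since the projection $X\to\Omega$ is proper and does not increase lengths.

For a horizontal unit vector $U$ and a vertical unit vector $V$, the formulas for a Riemannian submersion~\cite[9.36]{Bes} give
\begin{align}
\Ric_X(U,U)&\ge\Big(\Ric(g)-N\frac{\Hess R}R\Big)(U,U)-CR^2|\mathcal F|^2,\label{eq: hor}\\
\Ric_X(V,V)&\ge(N-1)\frac{1-|\nabla R|^2}{R^2}-\frac{\Delta R}R,\label{eq: ver}\\
|\Ric_X(U,V)|&\le C\big(R\,|\nabla\mathcal F|+|\mathcal F(\nabla R,\cdot)|\big).\label{eq: mix}
\end{align}

With $s=t/w$, put $a_1=\omega'(s)$ and $a_2=\omega(s)-s\omega'(s)$. Outside the collar put $a_1=0$ and $a_2=1$. Then $0\le a_1\le 1$ and
$0\le a_2\le 2(1-a_1)$, and $a_1\ne 0$ only where $t<\tau/2$. Moreover,
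\[R=a_1t+a_2w,\qquad dR=a_1dt+a_2dw .\]
Let $\lambda=a_1t/R$, so that $1-\lambda=a_2w/R$. Concavity of $\omega$ gives
\begin{equation}\label{eq: concave}
\frac{\Hess R}R\le\lambda\,\frac{\Hess t}t+(1-\lambda)\frac{\Hess w}w .
\end{equation}
By~\eqref{eq: hor}, \eqref{eq: concave}, \eqref{eq: w} and Lemma~\ref{lem: bend},
\[\Ric_X(U,U)\ge\lambda+(1-\lambda)K^{-1}-Kw^2\ge K^{-1}.\]
Next, $|\nabla R|\le a_1+\frac12(1-a_1)$, so $1-|\nabla R|^2\ge\frac12(1-a_1)\ge a_2/4$. Also $R\le w$ and $N\ge 2$. Thus~\eqref{eq: ver},
\eqref{eq: concave} and Lemma~\ref{lem: bend} give
\[\Ric_X(V,V)\ge\lambda+(1-\lambda)\Big(\frac1{4w^2}-K\Big)\ge 1 .\]
Finally, $\mathcal F(\nabla R,\cdot)=a_2\mathcal F(\nabla w,\cdot)$, so~\eqref{eq: mix} gives $|\Ric_X(U,V)|\le Kw$.

As $w$ is small, $\Ric_X\ge K^{-1}g_X$ over the interior of $\Omega$. By continuity the same holds on all of $X$.
\end{proof}

\section{Metrics on vector bundles}\label{sec: bundles}

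We use the following consequence of obstruction theory. Over an $n$-manifold, a vector bundle $\nu$ is a direct summand of any vector bundle
whose rank is at least $\operatorname{rank}\nu+n$.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $B$ be the interior of the compact manifold $V$. Take $Z$ from Lemma~\ref{lem: Z}, and let $d=\dim Z$. Since $\pi_i(Z)=0$ for
$2\le i\le n+2$, there is a map $V\to Z$ that induces an isomorphism of fundamental groups. Since $d>2n$, we may take it to be an embedding.
Let $\nu$ be its normal bundle, and let $W$ be a closed tubular neighborhood.

For any $A>0$ and any $p\ge p_0(Z,A)$, we apply Lemmas~\ref{lem: Z} and~\ref{lem: handles} and Proposition~\ref{prop: W}. We get an admissible
pair on $W\times\R^p$ with strictly convex boundary. By (C3) it is $O(p)$-invariant, and $f-A\log r$ is bounded. In particular, the hypersurface
$y_p=0$ is totally geodesic. Lemma~\ref{lem: corner} now gives a tame domain $\Omega$ with strictly convex boundary, obtained by rounding the
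corner of $W\times\R^{p-1}\times[0,\infty)$, and an admissible pair on $\Omega$.

By (C2), the exponents of $\Omega$ and of this pair are bounded in terms of $Z$ alone, independently of $B$, $A$ and $p$. So we can fix $A$,
depending only on $n$ and $\Gamma$, such that Lemma~\ref{lem: cap} applies with $N=n+2$ for every $p\ge p_0(Z,A)$. We may assume $p_0\ge 1$.
Set $m=d+p_0(Z,A)+2$.

Let $\xi$ have rank $\ge m$, and put $p=\operatorname{rank}\xi-d-2$. Then $\xi\cong\nu\oplus\zeta\oplus\R^{p-1}$, where $\zeta$ has rank $n+3$.
Extend $\zeta$ over $W$, and let $Y$ be its disk bundle over $W$. The interior of $Y$ is the total space of $\nu\oplus\zeta$ over $B$.
Up to rounding corners, the disk bundle of $\zeta$ over $\Omega$ is $Y\times[0,\infty)\times\R^{p-1}$. Its boundary is
\[\big(Y\cup(\pt Y\times[0,\infty))\big)\times\R^{p-1}\ \cong\ \operatorname{int}Y\times\R^{p-1}\ \cong\ E(\xi).\]
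By Lemma~\ref{lem: cap}, it has a complete metric with $\Ric>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: finite}]
Here $p=0$. If $\Gamma$ is trivial, let $Z=S^{2n}$ and embed $B$ in $Z$ by Whitney's theorem. Otherwise, choose $Z$ and the embedding as in the
previous proof. In both cases $Z$ has $\Ric>0$. Let $d=\dim Z$, and let $\nu$ and $W$ be as before. By Lemma~\ref{lem: handles} and
Proposition~\ref{prop: W}, $W$ has an admissible pair $(g,f)$ with strictly convex boundary.

If $\xi$ has rank $\ge d$, then $\xi=\nu\oplus\zeta$, where $\zeta$ has rank $\ge n\ge 3$. The disk bundle of $\zeta$ over $W$ is, up to
rounding corners, the disk bundle $D(\xi)$. So Lemma~\ref{lem: cap} gives $\Ric>0$ on $S(\xi)$.

To treat $E(\xi)$, consider $W\times[-1,1]$ with the metric $g+ds^2$ and the weight $f+\varepsilon s^2$. This pair is admissible for small
$\varepsilon>0$, because
\[\Ric_{f+\varepsilon s^2}(g+ds^2)=\Ric_f(g)+2\varepsilon\,ds^2-2\varepsilon s\,df\,ds-2\varepsilon^2s^2ds^2 .\]
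Multiply the metric by $e^{-2\tau u}$, where $u$ is a defining function of $\pt W$ and $\tau$ is a small constant. This makes
$\pt W\times[-1,1]$ strictly convex, and keeps $W\times\{\pm1\}$ totally geodesic. Apply Lemma~\ref{lem: corner} with $u_1=1-s^2$ and $u_2=u$,
and then apply Lemma~\ref{lem: cap}. Both constructions commute with $s\mapsto-s$. We obtain a metric with $\Ric>0$ on the double of $D(\xi)$,
for which the equator $S(\xi)$ is totally geodesic.

The slice $W\times\{0\}$ is totally geodesic and meets the boundary orthogonally. It is admissible and has strictly convex boundary, since its
metric is $C^2$-close to $g$. The metric of the equator is exactly the one that the proof of Lemma~\ref{lem: cap} produces from this slice.
So, if the parameters in that proof are small, the equator has $\Ric>0$ as well.

A small conformal change now gives a metric with $\Ric>0$ on $D(\xi)$ whose boundary is strictly convex and has an induced metric $g_0$ with
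$\Ric>0$. For small $\varepsilon>0$, the metric $dt^2+(2-e^{-\varepsilon t})^2g_0$ on $[0,\infty)\times S(\xi)$ is complete and has $\Ric>0$, and
its boundary has $\II=-\varepsilon g_0$. By Perelman's gluing theorem~\cite{Per}, two metrics with $\Ric>0$ and isometric compact boundaries,
whose second fundamental forms have positive sum, can be joined to a smooth metric with $\Ric>0$ by a change near the boundary. This gives the
required metric on $E(\xi)$.
\end{proof}

\section{Bundles with no nonnegative Ricci curvature}\label{sec: no}

If a complete $q$-manifold has $\Ric\ge 0$ and finitely generated fundamental group, then this group has polynomial growth of degree at most
$q$~\cite{Mil}, and hence is virtually nilpotent~\cite{Gr2}. Every group $\mathbb Z^j$ is the fundamental group of a closed $4$-manifold, and no
vector bundle of rank less than $j-4$ over such a manifold has a complete metric with $\Ric\ge 0$. So the number $m$ in
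Theorem~\ref{thm: main} cannot be chosen independently of $\Gamma$.

\begin{proof}[Proof of Corollary~\ref{cor: iff}]
The ``only if'' parts of (1) and (3) follow from the result just quoted. The rest of (1) is Theorem~\ref{thm: main}, applied to $\xi\oplus\R^p$.
For (2), a closed manifold of almost nonnegative Ricci curvature has virtually nilpotent fundamental group by~\cite{KW}. For (3), a finite complex is
homotopy equivalent to the interior of a compact manifold, namely a regular neighborhood in a Euclidean space, and (1) applies.
\end{proof}

\small
\begin{thebibliography}{HNW}

\bibitem[BB]{BB} L.~B\'erard-Bergery, {\it Certains fibr\'es \`a courbure de Ricci positive},
C. R. Acad. Sci. Paris {\bf 286} (1978).

\bibitem[Bes]{Bes} A.~L. Besse, {\it Einstein manifolds}, Springer, 1987.

\bibitem[BH]{BH} C.~B\"ar and B.~Hanke, {\it Boundary conditions for scalar curvature},
in Perspectives in Scalar Curvature, World Scientific, 2023.

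\bibitem[BW]{BW} I.~Belegradek and G.~Wei, {\it Metrics of positive Ricci curvature on bundles},
Int. Math. Res. Not. (2004); arXiv:math/0109167.

\bibitem[CG]{CG} J.~Cheeger and D.~Gromoll, {\it On the structure of complete manifolds of nonnegative curvature},
Ann. of Math. {\bf 96} (1972), 413--443.

\bibitem[GL]{GL} M.~Gromov and H.~B. Lawson, {\it The classification of simply connected manifolds of positive scalar curvature},
Ann. of Math. {\bf 111} (1980), 423--434.

\bibitem[Gr1]{Gr1} M.~Gromov, {\it Curvature, diameter and Betti numbers}, Comment. Math. Helv. {\bf 56} (1981), 179--195.

\bibitem[Gr2]{Gr2} M.~Gromov, {\it Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES {\bf 53} (1981), 53--73.

\bibitem[HNW]{HNW} E.~Hupp, A.~Naber and K.-H. Wang, {\it Lower Ricci curvature and nonexistence of manifold structure},
arXiv:2308.03909.

\bibitem[KW]{KW} V.~Kapovitch and B.~Wilking, {\it Structure of fundamental groups of manifolds with Ricci curvature bounded below},
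arXiv:1105.5955.

\bibitem[Li]{Li} W.-Q. Li, {\it Positive Bakry--\'Emery Ricci curvature on homotopy spheres}, arXiv:2608.24394.

\bibitem[Lot]{Lot} J.~Lott, {\it Some geometric properties of the Bakry--\'Emery--Ricci tensor},
Comment. Math. Helv. {\bf 78} (2003), 865--883.

\bibitem[Mil]{Mil} J.~Milnor, {\it A note on curvature and fundamental group}, J. Differential Geom. {\bf 2} (1968), 1--7.

\bibitem[Nas]{Nash} J.~C. Nash, {\it Positive Ricci curvature on fibre bundles}, J. Differential Geom. {\bf 14} (1979), 241--254.

\bibitem[Per]{Per} G.~Perelman, {\it Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers},
in Comparison Geometry, MSRI Publ. {\bf 30} (1997), 157--163.

\bibitem[RT]{RT} P.~Reiser and F.~Tripaldi, {\it Surgery and positive Bakry--\'Emery Ricci curvature}, arXiv:2410.18859.

\bibitem[SY]{SY} J.-P. Sha and D.~Yang, {\it Positive Ricci curvature on the connected sums of $S^n\times S^m$},
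J. Differential Geom. {\bf 33} (1991), 127--137.

\bibitem[Wal]{Wal} C.~T.~C. Wall, {\it Geometrical connectivity I}, J. London Math. Soc. (2) {\bf 3} (1971), 597--604.

\bibitem[We1]{Wei} G.~Wei, {\it Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups},
Bull. Amer. Math. Soc. {\bf 19} (1988), 311--313.

\bibitem[We2]{W2} G.~Wei, {\it Aspects of positively Ricci curved spaces: new examples and the fundamental group},
Ph.D. thesis, SUNY Stony Brook, 1989.

\bibitem[Wil]{Wil} B.~Wilking, {\it On fundamental groups of manifolds of nonnegative curvature},
Differential Geom. Appl. {\bf 13} (2000), 129--165.

\end{thebibliography}
\end{document}
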